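\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\poly}{\textup{poly}}
\newcommand{\polylog}{\textup{polylog}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\inprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\Par}[1]{\left(#1\right)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\teval}{\mathcal{T}_{\textup{eval}}}
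\newcommand{\tF}{\widetilde{F}}
\newcommand{\bX}{\overline{X}}

\title{A Chernoff Bound for Sums of Norms,\\ and the Price of Beating It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two facts summarize the sparsification of graphs. Independent sampling gives a sparsifier with $O(n\log n\cdot\eps^{-2})$ edges, and discrepancy theory removes the logarithm in nearly-linear time. We study both facts for sums of arbitrary seminorms on $\R^n$, a setting which includes sums of symmetric submodular functions. We show that the first extends in full and that the second fails.

Our main result is a Chernoff bound for Minkowski sums of independent random convex sets, in which mixed volumes play the role of leverage scores. The proof uses neither chaining nor a moment generating function. Instead, it assembles a random coloring from $O(\log n)$ partial colorings. As a consequence, we give a polynomial-time algorithm which sparsifies any sum of seminorms to $O(n\log n\cdot\eps^{-2})$ terms. This is optimal for independent sampling and improves the bound $O(n\log(\frac n\eps)\log^{2.5}n\cdot\eps^{-2})$ of \cite{JLLS23}. We then prove that saving a further factor of $t\le\log n$ requires $n\cdot 2^{\Omega(t)}$ evaluations of the summands. Thus, unlike for graphs, linear size cannot be reached with a nearly-linear number of evaluations.
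\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A sparsifier replaces a sum of many simple functions by a short weighted subsum which has nearly the same value everywhere. For the Laplacian of a graph on $n$ vertices, there are two ways to build one. The first is to sample edges independently. By the matrix Chernoff bound \cite{Rud99,Tro15}, sampling by effective resistances gives relative error $\eps$ with $O(n\log n\cdot\eps^{-2})$ edges \cite{SS11}. The second is to correlate the choices, which removes the logarithm \cite{BSS14}. The second approach was at first much slower, but it now runs in nearly-linear time \cite{LS17}. Jambulapati, Reis and Tian \cite{JRT24} explained this through a general framework for partial coloring. Their work suggests that beating the union bound need not cost more than sampling does.

Sparsification has since moved well beyond quadratic forms. Let $f_1,\dots,f_m$ be seminorms on $\R^n$ and let $F:=\sum_{i\in[m]}f_i$. We call $\tF=\sum_{i\in[m]}w_if_i$, with $w\in\R^m_{\ge0}$, an \emph{$\eps$-sparsifier} of $F$ if
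\[
|\tF(z)-F(z)|\le\eps F(z)\quad\text{for all } z\in\R^n.
\]
Its \emph{size} is the number of nonzero weights. This one problem contains cut sparsification of graphs and hypergraphs, $\ell_1$ subspace embeddings, and sums of symmetric submodular functions. Jambulapati, Lee, Liu and Sidford \cite{JLLS23} showed that sampling gives size $O(n\log(\frac n\eps)\log^{2.5}n\cdot\eps^{-2})$. To our knowledge this remains the best published bound for general seminorms. When each $f_i$ has rank one, sampling achieves $O(n\log n\cdot\eps^{-2})$ \cite{Tal90}. For that case Reis and Rothvoss \cite{RR26} recently proved that size $O(n\eps^{-2})$ is attainable, by an exponential-time construction.

Neither half of the picture for graphs was therefore available for general norms. No analog of the matrix Chernoff bound was known, and the chaining argument used in its place loses several logarithmic factors. It was also unclear whether fast algorithms could improve on sampling. This paper addresses both questions: how well does sampling do, and what does it cost to do better?

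\subsection{Our results}\label{ssec:results}

\paragraph{A Chernoff bound for convex bodies.}
Seminorms are the support functions of symmetric convex sets, and adding seminorms corresponds to Minkowski addition. For a compact convex set $A$ and a convex body $K$ in $\R^n$, define the \emph{leverage score}
\begin{equation}\label{eq:leverage}
\tau(A;K):=\frac{\textup{d}}{\textup{d}s}\log\Vol(K+sA)\Big|_{s=0^+}.
\end{equation}
This is a normalized mixed volume. It is additive in $A$, and $\tau(K;K)=n$. Our main result says that it controls concentration, just as $\textup{Tr}(\mathbf{K}^{-1}\mathbf{A})$ does for positive semidefinite matrices. Below, the mean of a random convex set is the set whose support function is the mean support function.

\begin{restatable}{theorem}{restatebodies}\label{thm:bodies}
Let $X_1,\dots,X_N$ be independent random compact convex subsets of $\R^n$, each taking finitely many values. Suppose the mean $K$ of $X:=X_1+\dots+X_N$ has nonempty interior, and that $\tau(X_j;K)\le\theta$ always. Then for $\eps\in(0,1]$, with probability at least
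\[
1-480\sqrt n\,\exp\Par{-\frac{\eps^2}{10^5\,\theta}},
\]
$X$ contains a translate of $(1-\eps)K$ and is contained in a translate of $(1+\eps)K$. If the $X_j$ are symmetric about the origin, no translations are needed.
\end{restatable}

The resulting requirement $\theta=O(\eps^2/\log n)$ is tight already when $K$ is a cube and the $X_j$ are random coordinate segments. We prove Theorem~\ref{thm:bodies} as a case of an abstract result, Theorem~\ref{thm:abstract}, in which $n$ is replaced by the total leverage of the summands. That result also gives a Chernoff bound in every convex cone with a self-concordant barrier (Corollary~\ref{cor:cones}).

\paragraph{Sparsifying sums of norms.}
Sampling proportionally to the scores \eqref{eq:leverage} gives the following algorithm, which we analyze in Section~\ref{sec:norms}.

\begin{restatable}{theorem}{restatenorms}\label{thm:norms}
Let $F=\sum_{i\in[m]}f_i$ be a sum of seminorms on $\R^n$ and let $\eps\in(0,1]$. Then $F$ has an $\eps$-sparsifier of size $O(n\log n\cdot\eps^{-2})$. Suppose that each $f_i$ can be evaluated in time $\teval$, and that $r\norm{z}_2\le F(z)\le R\norm{z}_2$ for all $z$ and given $r,R>0$. Then a randomized algorithm finds such a sparsifier, with high probability in $n$, in time
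\[
\Par{m+\poly\Par{\frac n\eps}}\cdot\polylog\Par{\frac{mnR}{r}}\cdot\teval.
\]
\end{restatable}

The size bounds of \cite{Tal90} for $\ell_1$, of \cite{BK96} for graph cuts and of \cite{CKN20} for hypergraph cuts are all special cases. Theorem~\ref{thm:norms} also gives size $O(n\log n\cdot\eps^{-2})$ in polynomial time for sums of symmetric submodular functions (Corollary~\ref{cor:symmetric}). Without symmetry, submodular sums can require $\Omega(n^2)$ terms (see \cite{BCCHZ26}). We show that $O(n\log n\cdot\eps^{-2})$ sampled terms still suffice if one modular function may be added and the error is measured against the symmetrized sum (Corollary~\ref{cor:general}).

\paragraph{The price of beating the union bound.}
In Section~\ref{sec:lower}, we prove that the remaining logarithm cannot be removed cheaply. A \emph{query} returns the value of one summand at one point.

\begin{restatable}{theorem}{restatelower}\label{thm:lower}
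There is a constant $c>0$ such that the following holds for all sufficiently large $n$, all $\eps\in(0,\frac1{30}]$, and all $P\in[2,n]$. There is a distribution over sums of $O(n\log n\cdot\eps^{-2})$ seminorms on $\R^n$ on which no algorithm making at most $nP$ queries returns an $\eps$-sparsifier of size at most
\[
\frac{c\,n}{\eps^2}\cdot\frac{\log n}{\log P}
\]
with probability at least $\frac12$. Each summand is the Lov\'asz extension of a symmetric submodular function, depends on $O(\log P)$ known coordinates, and is known in advance up to a factor of $2$. Every sum in the support has an exact sparsifier of size at most $n$.
\end{restatable}

For fixed $\eps$, a nearly-linear number of queries therefore forces size $\Omega(n\log n/\log\log n)$, and linear size requires $n^{1+\Omega(1)}$ queries. The bound holds even for algorithms with unlimited computation. Nothing of this kind is true for quadratic summands with small supports, since a quadratic form in $s$ known variables is determined by $O(s^2)$ of its values.

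\paragraph{What we do not prove.}
We do not give a polynomial-time algorithm achieving linear size for general seminorms, and Theorem~\ref{thm:lower} does not rule one out. Also, Theorem~\ref{thm:norms} spends $\poly(n/\eps)$ queries on computing the sampling probabilities. The two theorems therefore do not determine the whole tradeoff between size and queries.

\subsection{Technical overview}\label{ssec:overview}

By symmetrization, it suffices to bound $\sum_i\sigma_if_i$ relative to $F$, where the $\sigma_i$ are independent signs and each $f_i$ has leverage at most $\theta$. The target is $O(\sqrt{\theta\log n})$. Discrepancy theory is normally used to improve on a random coloring. We use it to analyze one.

\paragraph{Online partial coloring.}
To certify that a signed combination $g$ of seminorms is nonnegative, we track the volume of the set of linear functions lying below $g$. We start from a small multiple of $F$ and process the summands in a given order. A summand whose leverage in the current body is small receives a fresh random sign, and any other summand is rejected. Every summand also receives a small positive drift. Accepted summands do not decrease the log-volume in expectation, and rejected ones increase it. Minkowski's inequality limits the total increase. We obtain a partial coloring with error $O(\sqrt\theta)$ in which at most a quarter of \emph{every prefix} of the order is rejected in expectation (Lemma~\ref{lem:online}).

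\paragraph{From partial colorings to random colorings.}
Recursing on the rejected summands takes $\log n$ rounds and gives error $O(\sqrt\theta\log n)$, which is too large by a factor of $\sqrt{\log n}$. To save this factor, we replace each sign by a sum of $L\approx\log n$ signs, which has magnitude about $\sqrt L$. If all these signs can be consumed in $O(L)$ rounds, the error after rescaling is $O(L\sqrt\theta/\sqrt L)$, as desired. This requires nearly every summand to be accepted in a constant fraction of the rounds. The prefix guarantee lets us arrange this: in each round, we move the summands that have fallen behind to the front (Proposition~\ref{prop:rademacher}).

\paragraph{Many small hidden constraints.}
Our hard instance consists of $n/s$ independent blocks of $s$ coordinates. Each block has a hidden set on which a random half of its summands drop in value, and finding this set takes $2^{\Omega(s)}$ queries. An algorithm that misses it can do no better than guess which summands to keep. It must succeed in every block, so it keeps $\Omega(\eps^{-2}\log n)$ summands in a typical one.

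\subsection{Related work}\label{ssec:related}

\paragraph{Volume and barrier arguments.}
The closest work is \cite{RR26}, which introduced the volume of a Minkowski difference as a tool for sparsification. It uses the separate convexity of this volume, for zonotopes, to show that a random reweighting satisfies a one-sided inclusion with probability $e^{-O(n)}$. We take our potential from there. Their framework was also applied to abelian Cayley graphs in \cite{BKMT26}. Moving a barrier while avoiding terms of high leverage is the method of \cite{BSS14,RR20}, and online partial colorings of vectors appear in \cite{LSS22}. Our reordering rule is a form of iterative reweighting, as in \cite{Cla95}. The pair of functions in Section~\ref{sec:lower} is due to Svitkina and Fleischer \cite{SF11}. What we add is the prefix guarantee, its use to derive sharp concentration for independent samples, and the tradeoff in Theorem~\ref{thm:lower}.

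\paragraph{Sampling bounds.}
Bounds with a single logarithm were recently obtained by chaining for spectral hypergraph sparsifiers \cite{LZ26}, and for general submodular sums, where the size is $O(n^2\log n\cdot\eps^{-2})$ \cite{BCCHZ26}. Both arguments use the combinatorial structure of their summands. Sparsification in cones with self-concordant barriers was studied in \cite{Sau25}. Theorem~\ref{thm:bodies} can also be read as a nonasymptotic, affine-invariant law of large numbers for random convex sets \cite{AV75}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation.}
We write $[m]:=\{1,\dots,m\}$ and assume $n\ge2$. Logarithms are natural. An event holds with high probability in $n$ if it fails with probability at most $n^{-C}$ for a constant $C$ of our choosing. A \emph{random sign} is uniform on $\{\pm1\}$. The next fact follows from the bound $\E Y^4\le3\norm{c}_2^4$, by the H\"older and Paley--Zygmund inequalities and the symmetry of $Y$.

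\begin{fact}\label{fact:signs}
If $Y=\sum_ic_i\sigma_i$ for independent random signs $\sigma_i$, then $\E|Y|\ge\frac12\norm{c}_2$ and $\Pr[Y\ge\frac12\norm{c}_2]\ge\frac3{32}$.
\end{fact}

\paragraph{Convex geometry.}
A function on $\R^n$ is \emph{sublinear} if it is convex and positively homogeneous. The sublinear functions are exactly the support functions $h_A(z):=\max_{y\in A}\inprod yz$ of nonempty compact convex sets $A$, and the seminorms are the even ones. We have $h_{A+B}=h_A+h_B$, and $A\subseteq B$ if and only if $h_A\le h_B$. A \emph{convex body} is a compact convex set with nonempty interior. We write $K\ominus A:=\{y\mid y+A\subseteq K\}$. We let $S_K$ be the surface area measure of $K$ on the unit sphere. For a polytope, it assigns to each outer facet normal the area of that facet.

\begin{fact}[Chapters 5 and 7, \cite{Sch14}]\label{fact:mixed}
Let $K$ be a convex body and let $A$ be nonempty, compact and convex.
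\begin{enumerate}
\item For $s\ge0$, $\Vol(K+sA)$ is a polynomial in $s$ with nonnegative coefficients. Its linear coefficient is $\int h_A\,\textup{d}S_K$, which is continuous in $K$ and invariant under translations of $A$.
\item We have $\int h_K\,\textup{d}S_K=n\Vol(K)$.
\item (Minkowski's inequality.) We have $\int h_A\,\textup{d}S_K\ge n\Vol(K)^{1-1/n}\Vol(A)^{1/n}$.
\end{enumerate}
In particular, $\tau(A;K)=\frac1{\Vol(K)}\int h_A\,\textup{d}S_K\ge0$.
\end{fact}

\paragraph{Submodular functions.}
All set functions $f:2^{[n]}\to\R$ in this paper have $f(\emptyset)=0$. Such a function is \emph{symmetric} if $f(S)=f([n]\setminus S)$ for all $S$. Sparsifiers of sums of set functions are defined as for seminorms, with sets in place of vectors. The Lov\'asz extension $\hat f$ of a submodular $f$ is sublinear \cite{Lov83}, and satisfies $\hat f(\mathbf 1_S)=f(S)$ and $\hat f(-\mathbf 1_S)=f([n]\setminus S)-f([n])$. If $f$ is also symmetric, then $\hat f$ is the seminorm
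\begin{equation}\label{eq:lovasz}
\hat f(z)=\int_{-\infty}^\infty f(\{v\mid z_v>t\})\,\textup{d}t.
\end{equation}

\section{Concentration via partial coloring}\label{sec:framework}

In this section, we derive a Chernoff bound from three properties of a potential function. Section~\ref{sec:barriers} supplies potentials which have them. Let $\cV$ be a real vector space with a distinguished convex cone containing $0$, and write $g\succeq h$ if $g-h$ lies in this cone. Let $\cA$ be a convex cone of \emph{summands}, all of which satisfy $a\succeq0$.

\begin{definition}[Barrier]\label{def:barrier}
A \emph{barrier} consists of a function $\Phi:\cV\to\R\cup\{-\infty\}$, with domain $\cD:=\{\Phi>-\infty\}$, and of scores $\tau(a;g)\ge0$ for $a\in\cA$ and $g\in\cD$. We require the following for every $g\in\cD$.
\begin{enumerate}
\item[\textup{(B1)}] We have $g\succeq0$, and $\tau(\cdot\,;g)$ is additive and positively homogeneous. For $\eta>0$, we have $\eta g\in\cD$ and $\tau(a;\eta g)=\frac1\eta\tau(a;g)$.
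\item[\textup{(B2)}] If $a\in\cA$, $s\in\R$ and $1+s\tau(a;g)>0$, then $\Phi(g+sa)\ge\Phi(g)+\log(1+s\tau(a;g))$.
\item[\textup{(B3)}] If also $g\in\cA$, then $\Phi(g+\sum_is_ia_i)\le\Phi(g)+\sum_is_i\tau(a_i;g)$ for all finite families of $a_i\in\cA$ and $s_i\in\R$.
\end{enumerate}
\end{definition}

The example to keep in mind is $\Phi=\log\det$ on positive definite matrices. For the rest of the section, we fix a barrier and a reference element $k\in\cA\cap\cD$, and we write $\tau(a):=\tau(a;k)$. We measure one-sided error by the \emph{deficit}
\[
D(g):=\inf\{s\ge0\mid g+sk\succeq0\}.
\]
By definition, $D$ is subadditive and positively homogeneous, and hence convex. Also $D(-k)\le1$, and $g\succeq h$ implies $D(g)\le D(h)$. Since $k\succeq0$, the inequality $D(g)<s$ implies $g+sk\succeq0$. Finally,
\begin{equation}\label{eq:single}
D(a)=0\quad\text{and}\quad D(-a)\le\tau(a)\qquad\text{for all }a\in\cA.
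\end{equation}
Indeed, for $t>\tau(a)$, (B2) gives $k-\frac1ta\in\cD$, so $tk-a\succeq0$ by (B1).

\subsection{Online partial coloring}\label{ssec:online}

We begin with the only step which uses the potential directly.

\begin{lemma}\label{lem:online}
Let $a_1,\dots,a_m\in\cA$, $\eta>0$, and $\beta_1,\dots,\beta_m\in(0,1]$. There is a procedure which considers $i=1,\dots,m$ in turn. Based only on $x_1,\dots,x_{i-1}$, it either \emph{rejects} $i$ and sets $x_i=0$, or \emph{accepts} $i$ and sets $x_i$ to a fresh random sign. It always ends with
\[
\eta k+\sum_{i\in[m]}(x_i+\beta_i)a_i\succeq0,
\]
and for every $j\in[m]$,
\[
\E\sum_{\substack{i\le j\\ i\textup{ rejected}}}\beta_i^2\le\frac4\eta\sum_{i\le j}\beta_i\tau(a_i).
\]
\end{lemma}
\begin{proof}
Let $g_0:=\eta k\in\cD$. Given $g_{i-1}\in\cD$, let $t_i:=\tau(a_i;g_{i-1})$ and accept $i$ if and only if $t_i\le\beta_i/2$. Set $g_i:=g_{i-1}+(x_i+\beta_i)a_i$ and $u_i:=(x_i+\beta_i)t_i$. In both cases $u_i\ge-\frac12$, so (B2) gives $g_i\in\cD$ and
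\[
\Phi(g_i)-\Phi(g_{i-1})\ge\log(1+u_i).
\]
In particular $g_m\succeq0$, which is the first claim.

Condition on $x_1,\dots,x_{i-1}$. If $i$ is accepted, we use $\log(1+u)\ge u-u^2$ for $u\ge-\frac12$ to get
\[
\E\log(1+u_i)\ge\beta_it_i-(1+\beta_i^2)t_i^2\ge t_i(\beta_i-2t_i)\ge0.
\]
If $i$ is rejected, then $\log(1+u_i)\ge\log(1+\beta_i^2/2)\ge\beta_i^2/4$. We sum over $i\le j$ and apply (B3) at $g_0$:
\[
\frac14\,\E\sum_{\substack{i\le j\\ i\text{ rejected}}}\beta_i^2\le\E\,\Phi(g_j)-\Phi(g_0)\le\frac1\eta\sum_{i\le j}\E[x_i+\beta_i]\,\tau(a_i).
\]
The second claim follows because $\E x_i=0$.
\end{proof}

\subsection{Random colorings}\label{ssec:random}

Recursing on the rejected summands gives a first bound for independent signs. We will apply it only to a small remainder.

\begin{lemma}\label{lem:variance}
Let $a_1,\dots,a_m\in\cA$ and $v:=\sum_{i\in[m]}\tau(a_i)^2$. For independent random signs $\sigma_i$,
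\[
\E\,D\Big(\sum_{i\in[m]}\sigma_ia_i\Big)\le34\sqrt v.
\]
\end{lemma}
\begin{proof}
Let $C_m$ be the smallest constant that can replace $34$ for all families of at most $m$ summands. By \eqref{eq:single}, $C_m\le\sqrt m$ is finite, and we may discard summands with $\tau(a_i)=0$. Run Lemma~\ref{lem:online} with $\eta=16\sqrt v$ and $\beta_i=\tau(a_i)/\sqrt v$, using $\sigma_i$ as the sign of an accepted index $i$. Let $J$ be the rejected set. The two conclusions of Lemma~\ref{lem:online}, together with \eqref{eq:single}, give
\[
D\Big(\sum_{i\notin J}\sigma_ia_i\Big)\le\eta+\sum_{i\in[m]}\beta_i\tau(a_i)=17\sqrt v,
\qquad
\E\sum_{i\in J}\tau(a_i)^2\le\frac v4.
\]
The signs indexed by $J$ were never read, so they are independent random signs given the run of the procedure. By Jensen's inequality, the expected deficit of their sum is at most $C_m\sqrt v/2$. Hence $C_m\le17+C_m/2$.
\end{proof}

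We now give our main estimate. It uses the fact that Lemma~\ref{lem:online} controls every prefix of an order which we are free to choose.

\begin{proposition}\label{prop:rademacher}
Let $a_1,\dots,a_m\in\cA$ satisfy $\tau(a_i)\le\theta$ for some $\theta>0$, and let $v:=\sum_{i\in[m]}\tau(a_i)^2$. For $\lam\in(0,1]$ and independent random signs $\sigma_i$,
\[
\E\,D\Bigg(\sum_{i\in[m]}\sigma_ia_i+\lam\Big(k+\sum_{i\in[m]}a_i\Big)\Bigg)\le120\sqrt v\,\exp\Par{-\frac{\lam^2}{2048\,\theta}}.
\]
\end{proposition}
\begin{proof}
Let $b:=k+\sum_ia_i\succeq0$ and $L:=\lfloor\lam^2/(1024\theta)\rfloor$. We will bound the left-hand side by $68\sqrt v\cdot3^{-L/2}$. This suffices, as $68\sqrt3\le120$ and $\log3\ge1$. If $L=0$, the bound follows from Lemma~\ref{lem:variance}. So assume $L\ge1$, and note that $\beta:=4\sqrt\theta\le1$.

Give each index $i$ a stack of $L$ independent random signs, and let $y_i$ be their sum. Call $i$ \emph{live} while its stack has an unread sign. Let $r_i$ be the number of times $i$ has been rejected so far, and define its weight as $w_i:=2^{r_i}\tau(a_i)^2$. We perform $4L$ rounds. In each round, we sort the live indices by nonincreasing weight and run Lemma~\ref{lem:online} on them in this order, with $\eta$ and all $\beta_i$ equal to $\beta$. An accepted index reads the next sign from its stack. At any time, the unread signs are independent random signs given everything read so far.

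We first show that few indices stay live. Condition on the state at the start of a round, and let $w_{(1)}\ge\dots\ge w_{(\ell)}$ be the live weights, with $w_{(\ell+1)}:=0$. Let $N_j$ be the number of rejections among the first $j$ indices. Lemma~\ref{lem:online} gives $\E N_j\le4j\theta/\beta^2=j/4$. Summing by parts, the expected weight of the rejected indices is
\[
\sum_{j\in[\ell]}\Par{w_{(j)}-w_{(j+1)}}\E N_j\le\frac14\sum_{j\in[\ell]}w_{(j)}.
\]
So each round multiplies the total live weight by at most $\frac54$ in expectation. An index in the final live set $J$ was accepted fewer than $L$ times, and thus has $r_i\ge3L$. Therefore
\begin{equation}\label{eq:live}
\E\sum_{i\in J}\tau(a_i)^2\le v\Par{\frac54}^{4L}2^{-3L}\le v\cdot3^{-L}.
\end{equation}

Next, write $y_i=y_i'+y_i''$, where $y_i'$ sums the signs that were read and $y_i''$ sums the others. We add the first conclusion of Lemma~\ref{lem:online} over all rounds, and add $\beta a_i\succeq0$ for each round in which $i$ was not live. This yields $\sum_iy_i'a_i+4L\beta b\succeq0$. Each $i\in J$ has at most $L$ unread signs, and the other indices have none. Applying Lemma~\ref{lem:variance} to the unread signs, and then Jensen's inequality with \eqref{eq:live},
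\begin{equation}\label{eq:stacks}
\E\,D\Big(\sum_{i\in[m]}y_ia_i+4L\beta b\Big)\le\E\,D\Big(\sum_{i\in J}y_i''a_i\Big)\le34\sqrt{Lv}\cdot3^{-L/2}.
\end{equation}

Finally, the vector $y$ has the same distribution as $(\sigma_i|y_i|)_{i\in[m]}$ with $\sigma$ independent of $y$. Let $\mu:=\E|y_i|$, so $\mu\ge\sqrt L/2$ by Fact~\ref{fact:signs}. Since $D$ is convex, \eqref{eq:stacks} remains true when each $y_i$ is replaced by $\mu\sigma_i$. Dividing by $\mu$ gives
\[
\E\,D\Big(\sum_{i\in[m]}\sigma_ia_i+\frac{4L\beta}\mu b\Big)\le68\sqrt v\cdot3^{-L/2}.
\]
The claim follows from $4L\beta/\mu\le32\sqrt{L\theta}\le\lam$.
\end{proof}

\subsection{Independent sums}\label{ssec:sums}

A symmetrization argument turns Proposition~\ref{prop:rademacher} into the main result of this section.

\begin{theorem}\label{thm:abstract}
Let $X_1,\dots,X_N$ be independent random elements of $\cA$, each taking finitely many values, with $\tau(X_j)\le\theta$ always. Let $X:=\sum_jX_j$ and $\bX:=\E X$. Suppose that $\bX\preceq k$, and let $d\ge\max(1,\tau(\bX))$. Then for $\eps\in(0,1]$,
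\[
\Pr\big[-\eps k\preceq X-\bX\preceq\eps k\big]\ge1-480\sqrt d\,\exp\Par{-\frac{\eps^2}{10^5\,\theta}}.
\]
\end{theorem}
\begin{proof}
Let $\lam:=\eps/6$. We may assume $\theta\le\lam^2$, as otherwise the right-hand side is negative. Define
\[
Y_\pm:=\pm(X-\bX)+\lam(2k+X+\bX).
\]
Let $X'=\sum_jX_j'$ be an independent copy of $X$. By convexity of $D$, replacing $\bX$ by $X'$ can only increase $\E D(Y_\pm)$. Swapping $X_j$ with $X_j'$ preserves both their joint distribution and their sum. So for independent random signs $\sigma_j$,
\begin{align*}
\E\,D(Y_\pm)&\le\E\,D\Big(\sum_{j\in[N]}\sigma_j(X_j-X_j')+\lam(2k+X+X')\Big)\\
&\le2\,\E\,D\Big(\sum_{j\in[N]}\sigma_jX_j+\lam(k+X)\Big)\le240\sqrt{\theta d}\,\exp\Par{-\frac{\lam^2}{2048\,\theta}}.
\end{align*}
The last step applied Proposition~\ref{prop:rademacher} given the $X_j$, and used $\E\sum_j\tau(X_j)^2\le\theta\,\tau(\bX)\le\theta d$. Since $\sqrt\theta\le\lam$ and $36\cdot2048\le10^5$, Markov's inequality shows that $D(Y_+)<\lam$ and $D(Y_-)<\lam$ both hold with the claimed probability. In that case $Y_\pm+\lam k\succeq0$. Writing $\Delta:=X-\bX$ and using $X+\bX\preceq\Delta+2k$, we get
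\[
(\lam\pm1)\Delta+5\lam k\succeq0.
\]
The conclusion follows from $\frac{5\lam}{1-\lam}\le\eps$.
\end{proof}

\section{Barriers}\label{sec:barriers}

In this section, we verify Definition~\ref{def:barrier} for convex bodies (Section~\ref{ssec:volume}) and for cones with self-concordant barriers (Section~\ref{ssec:cones}).

\subsection{The volume barrier}\label{ssec:volume}

We need a classical bound on the volume lost in a Minkowski difference (see \cite{Mat78}). We include a proof for completeness.

\begin{lemma}\label{lem:erosion}
For a convex body $K$ and a nonempty compact convex set $A$,
\[
\Vol(K\ominus A)\ge(1-\tau(A;K))\Vol(K).
\]
\end{lemma}
\begin{proof}
Both sides are invariant under translating $A$, so assume $0\in A$. First let $K$ be a polytope with facets $G_j$ and outer unit normals $\nu_j$. Fix points $p_j\in A$ with $\inprod{p_j}{\nu_j}=h_A(\nu_j)\ge0$. Given $y\in K\setminus(K\ominus A)$, let $t\in[0,1)$ be maximal with $y+tA\subseteq K$. Some facet constraint is then tight, that is, $\inprod y{\nu_j}+th_A(\nu_j)=h_K(\nu_j)$ for some $j$. Hence $y+tp_j\in G_j$. So $K\setminus(K\ominus A)$ is covered by the prisms $G_j-[0,1]p_j$, whose total volume is
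\[
\sum_j\Vol_{n-1}(G_j)\,h_A(\nu_j)=\tau(A;K)\Vol(K).
\]
For general $K$, take polytopes $K'\subseteq K$ converging to $K$, and use $K'\ominus A\subseteq K\ominus A$ with the continuity in Fact~\ref{fact:mixed}.
\end{proof}

Now let $\cV$ be the space of continuous, positively homogeneous functions on $\R^n$, and let $\cA$ be the cone of sublinear functions. For $g\in\cV$, define the compact convex set
\[
W(g):=\{y\in\R^n\mid\inprod yz\le g(z)\text{ for all }z\in\R^n\}.
\]
We write $g\succeq0$ if $W(g)\ne\emptyset$, that is, if $g$ dominates some linear function. Such functions form a convex cone. It contains $\cA$, because $W(h_A)=A$. If $g$ is even, then averaging over $\pm z$ shows that
\begin{equation}\label{eq:even}
g\succeq0\iff g(z)\ge0\text{ for all }z\in\R^n.
\end{equation}

\begin{lemma}\label{lem:volume}
The function $\Phi(g):=\log\Vol(W(g))$, with scores $\tau(h_A;g):=\tau(A;W(g))$, is a barrier. Moreover, $\tau(k;k)=n$ for all $k\in\cA\cap\cD$.
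\end{lemma}
\begin{proof}
Fix $g\in\cD$ and let $K:=W(g)$. Property (B1) and the last claim follow from Fact~\ref{fact:mixed} and $W(\eta g)=\eta K$. For (B2), let $a=h_A$. If $s\ge0$, then $W(g+sa)\supseteq K+sA$, and we apply the first item of Fact~\ref{fact:mixed}. If $s<0$, then $W(g+sa)\supseteq K\ominus|s|A$, and we apply Lemma~\ref{lem:erosion}.

For (B3), suppose $g\in\cA$, so that $g=h_K$. Let $K':=W(g+\sum_is_ia_i)$, which we may assume has positive volume. Since $h_{K'}\le h_K+\sum_is_ia_i$, Minkowski's inequality gives
\[
\Par{\frac{\Vol(K')}{\Vol(K)}}^{1/n}\le\frac{\int h_{K'}\,\textup{d}S_K}{n\Vol(K)}\le1+\frac1n\sum_is_i\tau(a_i;g).
\]
Taking logarithms and using $\log(1+u)\le u$ completes the proof.
\end{proof}

\restatebodies*
\begin{proof}
Apply Theorem~\ref{thm:abstract} to the support functions $h_{X_j}$, using the barrier of Lemma~\ref{lem:volume} with $k=h_K$ and $d=n$. The relation $h_X-(1-\eps)h_K\succeq0$ says that $y+(1-\eps)K\subseteq X$ for some $y$, and the upper inclusion is analogous. In the symmetric case, \eqref{eq:even} lets us take both translations to be zero.
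\end{proof}

\subsection{Self-concordant barriers}\label{ssec:cones}

Let $\mathcal C$ be a closed, pointed, full-dimensional convex cone in a finite-dimensional space. Let $B$ be a $\nu$-logarithmically homogeneous self-concordant barrier for $\mathcal C$, where $\nu\ge1$. For $g\in\textup{int}\,\mathcal C$ and $a\in\mathcal C$, set $\tau(a;g):=-\inprod{\nabla B(g)}a$. We recall from Section 2.3 of \cite{NN94} that $B$ is convex and tends to $\infty$ at the boundary of $\mathcal C$, and that
\begin{equation}\label{eq:sc}
\tau(g;g)=\nu,\qquad\tau(a;\eta g)=\tfrac1\eta\tau(a;g),\qquad\sqrt{\inprod a{\nabla^2B(g)a}}\le\tau(a;g).
\end{equation}

\begin{corollary}\label{cor:cones}
Let $X_1,\dots,X_N$ be independent random elements of $\mathcal C$, each taking finitely many values. Suppose their sum $X$ has mean $k\in\textup{int}\,\mathcal C$, and that $\tau(X_j;k)\le\theta$ always. Then for $\eps\in(0,1]$, with probability at least $1-480\sqrt\nu\exp(-10^{-5}\eps^2/\theta)$, we have $(1-\eps)k\preceq X\preceq(1+\eps)k$ in the order of $\mathcal C$.
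\end{corollary}
\begin{proof}
Take $\cA=\mathcal C$, and $\Phi=-B$ with domain $\textup{int}\,\mathcal C$. Property (B1) follows from \eqref{eq:sc}, and (B3) from the convexity of $B$. For (B2), let $\psi(s):=\exp(\Phi(g+sa))$. The inequality in \eqref{eq:sc} says that $\psi''\ge0$ on the open interval where $g+sa\in\textup{int}\,\mathcal C$. So $\psi(s)\ge\psi(0)(1+s\tau(a;g))$ on this interval. As $\psi$ tends to $0$ at a finite endpoint, the interval contains every $s$ with $1+s\tau(a;g)>0$. Now apply Theorem~\ref{thm:abstract} with $d=\nu$.
\end{proof}

For the positive semidefinite cone with $B=-\log\det$, this recovers the sampling bounds of \cite{Rud99,SS11} up to constants.

\section{Sparsifying sums of norms}\label{sec:norms}

We now apply the volume barrier to sparsification. We analyze importance sampling in Section~\ref{ssec:sampling}, compute the probabilities and prove Theorem~\ref{thm:norms} in Section~\ref{ssec:compute}, and treat submodular functions in Section~\ref{ssec:submodular}. Throughout, $\succeq$, $\cD$ and $\tau$ are as in Section~\ref{ssec:volume}.

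\subsection{Importance sampling}\label{ssec:sampling}

We allow a part $G$ of the sum to be kept exactly, in analogy with the ultrasparsifiers of \cite{JRT24}. The number of samples then depends only on the total leverage of the remaining part.

\begin{proposition}\label{prop:sampling}
Let $f_1,\dots,f_m,G$ be sublinear, let $F:=\sum_if_i$, and suppose $k:=F+G\in\cD$. Let $u_i\ge\tau(f_i;k)$ be positive numbers with sum $U\ge2$, and let $\eps,\delta\in(0,1]$. Draw $N=\lceil CU\eps^{-2}\log\frac U\delta\rceil$ independent indices $i_1,\dots,i_N$, where $i$ has probability $u_i/U$ and $C$ is a sufficiently large constant. Then with probability at least $1-\delta$,
\[
\tF:=\sum_{j\in[N]}\frac U{Nu_{i_j}}f_{i_j}\quad\text{satisfies}\quad-\eps k\preceq\tF-F\preceq\eps k.
\]
If all the functions are seminorms, then $|\tF(z)-F(z)|\le\eps k(z)$ for all $z$.
\end{proposition}
\begin{proof}
The $N$ summands of $\tF$ are independent and have leverage at most $U/N$ with respect to $k$. Further, $\E\tF=F\preceq k$ and $\tau(F;k)\le U$. Apply Theorem~\ref{thm:abstract} with $\theta=U/N$ and $d=U$. The last claim is \eqref{eq:even}.
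\end{proof}

When $G=0$, the scores sum to $n$. For a connected graph with $f_e(z)=w_e|z_u-z_v|$, restricted to vectors with zero sum, $\Vol(W(F))$ is proportional to the weighted number of spanning trees. In that case $\tau(f_e;F)$ is $w_e$ times the effective resistance of $e$.

The assumption $F\in\cD$ is no restriction when $G=0$. After subtracting a linear function from each $f_i$, we may assume that $0\in W(f_i)$, and for seminorms nothing needs to be subtracted. Every $f_i$ then depends only on the orthogonal projection of its argument onto the span of $W(F)$. We may work in this subspace, where $W(F)$ has nonempty interior.

\subsection{Computing the sampling probabilities}\label{ssec:compute}

We estimate the scores by comparing volumes. An evaluation oracle for $h_K$ is a validity oracle for $K$, from which a weak membership oracle can be built in polynomial time (Chapter 4, \cite{GLS88}). Combining this with the volume algorithm of \cite{DFK91} gives the following.

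\begin{proposition}[\cite{GLS88,DFK91}]\label{prop:dfk}
Let $K\subset\R^n$ be a convex body with $r\norm{z}_2\le h_K(z)\le R\norm{z}_2$ for all $z$, where $r,R>0$ are given. For $\alpha,\delta\in(0,1)$, a randomized algorithm estimates $\Vol(K)$ to relative error $\alpha$ with probability at least $1-\delta$. Its running time and its number of evaluations of $h_K$ are $\poly(n,\frac1\alpha,\log\frac Rr,\log\frac1\delta)$.
\end{proposition}

\begin{lemma}\label{lem:scores}
Let $F=\sum_{i\in[m]}f_i$ be a sum of seminorms with $r\norm{z}_2\le F(z)\le R\norm{z}_2$. In time $\poly(m,n,\log\frac Rr)\cdot\teval$ we can compute, with high probability in $n$, positive numbers $u_i\ge\tau(f_i;F)$ with $\sum_iu_i\le5n$.
\end{lemma}
\begin{proof}
Let $\tau_i:=\tau(f_i;F)\in[0,n]$ and $\rho_i:=\Vol(W(F+\frac1nf_i))/\Vol(W(F))$. By (B2) and (B3),
\[
1+\frac{\tau_i}n\le\rho_i\le e^{\tau_i/n}\le1+\frac{2\tau_i}n.
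\]
The bodies involved have support functions $F$ and $F+\frac1nf_i$, which lie between $r\norm{\cdot}_2$ and $2R\norm{\cdot}_2$. Since $\rho_i\le3$, Proposition~\ref{prop:dfk} with $\alpha=\frac1{10m}$ gives estimates $\hat\rho_i$ with $|\hat\rho_i-\rho_i|\le\frac1m$ for all $i$. Set $u_i:=n(\hat\rho_i-1+\frac2m)$. Then $\tau_i+\frac nm\le u_i\le2\tau_i+\frac{3n}m$, and $\sum_i\tau_i=n$.
\end{proof}

To make the dependence on $m$ nearly linear, we first shorten the sum with the algorithm of \cite{JLLS23}.

\begin{proposition}[Theorem 1.1 and Corollary 1.2, \cite{JLLS23}]\label{prop:jlls}
Under the assumptions of the algorithmic part of Theorem~\ref{thm:norms}, an $\eps$-sparsifier of size $O(n\log(\frac n\eps)\log^{2.5}n\cdot\eps^{-2})$ can be found with high probability in time $(m+\poly(n))\cdot\polylog(\frac{mnR}r)\cdot\teval$. For symmetric submodular functions with integer values at most $R$, the same size is achieved in time $(mn+\poly(n))\cdot\polylog(mnR)\cdot\teval$.
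\end{proposition}

\restatenorms*
\begin{proof}
For existence, apply Proposition~\ref{prop:sampling} in the span of $W(F)$, with $G=0$, $u_i=\tau(f_i;F)+\frac nm$ and $\delta=\frac12$. For the algorithm, first compute an $\frac\eps3$-sparsifier $F'$ of $F$ by Proposition~\ref{prop:jlls}. It has $\poly(\frac n\eps)$ summands and lies between $\frac r2\norm{\cdot}_2$ and $2R\norm{\cdot}_2$. Apply Lemma~\ref{lem:scores} to $F'$, and then Proposition~\ref{prop:sampling} with $G=0$, error $\frac\eps3$ and $\delta=1/\poly(n)$. The result has size $O(n\log n\cdot\eps^{-2})$. It is an $\eps$-sparsifier of $F$, because $(1\pm\frac\eps3)^2\in[1-\eps,1+\eps]$.
\end{proof}

\subsection{Submodular functions}\label{ssec:submodular}

\begin{corollary}\label{cor:symmetric}
Every sum $F$ of $m$ symmetric submodular functions on $[n]$ has an $\eps$-sparsifier of size $O(n\log n\cdot\eps^{-2})$. If the summands have integer values at most $R$, one can be found with high probability in $n$ in time $(mn+\poly(\frac n\eps))\cdot\polylog(mnR)\cdot\teval$.
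\end{corollary}
\begin{proof}
Existence is Theorem~\ref{thm:norms} applied to the Lov\'asz extensions. For the algorithm, let $F'$ be an $\frac\eps3$-sparsifier from Proposition~\ref{prop:jlls}. Its nonzero values lie in $[\frac12,2mR]$. Its zero sets are closed under unions and complements, so they are the unions of the parts of a partition of $[n]$. Two elements lie in different parts exactly when a zero set separates them. We can therefore find the partition in polynomial time by submodular minimization \cite{GLS88}.

By \eqref{eq:lovasz}, the extension of each summand of $F'$ vanishes on the vectors that are constant on every part. So it suffices to consider vectors $z$ which sum to zero on every part. For such $z$, some part contains two entries that differ by at least $\norm{z}_\infty$. Then \eqref{eq:lovasz} gives $\frac12\norm{z}_\infty\le\hat F'(z)\le4mR\norm{z}_\infty$. We finish as in the proof of Theorem~\ref{thm:norms}, working in this subspace.
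\end{proof}

Proposition~\ref{prop:sampling} does not require symmetry, so it also applies to general submodular sums. In the next statement the weights come from sampling, but we only claim the existence of the modular term.

\begin{corollary}\label{cor:general}
Let $F=\sum_{i\in[m]}f_i$ be a sum of submodular functions on $[n]$, and let $\eps\in(0,1]$. There are a nonnegative combination $\tF$ of $O(n\log n\cdot\eps^{-2})$ of the $f_i$ and a modular function $\ell$ such that for all $S\subseteq[n]$,
\[
\big|\tF(S)+\ell(S)-F(S)\big|\le\eps\big(F(S)+F([n]\setminus S)-F([n])\big).
\]
\end{corollary}
\begin{proof}
Identify each function with its Lov\'asz extension. Proposition~\ref{prop:sampling} with $G=0$ gives $\tF$ and linear functions $\ell_1,\ell_2$ with $\tF-(1-\eps)F\ge\ell_1$ and $(1+\eps)F-\tF\ge\ell_2$. Setting $\ell:=\frac12(\ell_2-\ell_1)$ and $c:=\frac1{2\eps}(\ell_1+\ell_2)$, these inequalities read
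\[
|\tF+\ell-F|\le\eps(F-c).
\]
In particular $F\ge c$, so $-c(z)=c(-z)\le F(-z)$. Now take $z=\mathbf 1_S$.
\end{proof}

\section{The price of beating the union bound}\label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}. We describe the hard instance in Section~\ref{ssec:instance} and analyze it in Section~\ref{ssec:analysis}.

\subsection{The hard instance}\label{ssec:instance}

Let $s$ be a positive multiple of $8$, let $V$ be a set of size $s$, and let $H\subset V$ have size $s/2$. Following \cite{SF11}, define for $S\subseteq V$
\[
g(S):=\min(|S|,s-|S|),\qquad g_H(S):=\min\Par{g(S),\ \frac{3s}4-\big||S\cap H|-|S\setminus H|\big|}.
\]
We say that $S$ \emph{hits} $H$ if $\big||S\cap H|-|S\setminus H|\big|>s/4$.

\begin{lemma}\label{lem:gadget}
The functions $g$ and $g_H$ are symmetric and submodular, and $\frac12g\le g_H\le g$. Both equal $1$ on singletons, while $g(H)=\frac s2$ and $g_H(H)=\frac s4$. They agree on every set that does not hit $H$. A fixed set hits a uniformly random $H$ with probability at most $2e^{-s/16}$.
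\end{lemma}
\begin{proof}
Symmetry follows from $|H|=s/2$. The function $g$ is concave in $|S|$, so it is submodular. We have $g_H(S)=2\,\textup{rk}(S)-|S|$, where
\[
\textup{rk}(S):=\min\Par{\frac s2,\ \min\Par{|S\cap H|,\frac{3s}8}+\min\Par{|S\setminus H|,\frac{3s}8}}
\]
is the rank function of a truncated partition matroid. So $g_H$ is submodular too. The second term in the definition of $g_H$ is always at least $\frac s4\ge\frac12g(S)$, and it is at least $\frac s2\ge g(S)$ unless $S$ hits $H$. The stated values follow by substitution. Finally, $S$ hits $H$ exactly when $|S\cap H|$ is more than $s/8$ away from its mean $|S|/2$. Hoeffding's inequality for $s/2$ draws without replacement \cite{Hoe63} bounds the probability of this by $2e^{-s/16}$.
\end{proof}

Given $n$, $\eps$ and $P$ as in Theorem~\ref{thm:lower}, let $s$ be the smallest positive multiple of $8$ with
\begin{equation}\label{eq:s}
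e^{s/16}\ge2720\,s^2P,
\end{equation}
so that $s=\Theta(\log P)$. Take $B:=\lfloor n/s\rfloor$ disjoint blocks $V_1,\dots,V_B\subseteq[n]$ of size $s$. For large $n$, we have $B\ge\frac n{2s}\ge\sqrt n$. Each block $b$ independently receives a uniformly random $H_b\subset V_b$ of size $s/2$, and has $M:=\lceil\eps^{-2}\log n\rceil$ summands. Each summand $i$ receives an independent random sign $\xi_i$, its \emph{type}. For $i$ in block $b$, we set
\[
f_i(S):=\begin{cases}g(S\cap V_b)&\text{if }\xi_i=1,\\ g_{H_b}(S\cap V_b)&\text{if }\xi_i=-1.\end{cases}
\]
Each block has at most two distinct summands, so $F:=\sum_if_i$ has an exact sparsifier of size at most $2B\le n$.

\subsection{Analysis}\label{ssec:analysis}

We first show that a short reweighting of a block, chosen without seeing the types, fails with noticeable probability.

\begin{lemma}\label{lem:blind}
Fix a block $b$, its set $H_b$, and nonnegative weights $w_i$ on its $M$ summands, of which at most $10^{-4}\eps^{-2}\log B$ are nonzero. With probability at least $\frac1{22\sqrt B}$ over the types in this block, there is a set $S\subseteq V_b$ with $|\sum_i(w_i-1)f_i(S)|>\eps F(S)$.
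\end{lemma}
\begin{proof}
Summands of other blocks vanish on subsets of $V_b$, so all sums below are over block $b$. Let $c_i:=w_i-1$, and let $J$ be the support of $w$. If $|\sum_ic_i|>\eps M$, then any singleton is violated. So assume $|\sum_ic_i|\le\eps M$. Since $|J|\le M/4$,
\[
\sum_{i\in J}|c_i|\ge(1-\eps)M-|J|\ge\frac M2.
\]
Split $J$ into groups of size at most $\lfloor(30\eps)^{-2}\rfloor\ge(1800\eps^2)^{-1}$. This needs at most $1+0.18\log B$ groups. For each group $I$, Fact~\ref{fact:signs} shows that with probability at least $\frac3{32}$,
\[
\sum_{i\in I}c_i\xi_i\ge\frac12\Big(\sum_{i\in I}c_i^2\Big)^{1/2}\ge15\eps\sum_{i\in I}|c_i|.
\]
Also, $\sum_{i\notin J}c_i\xi_i\ge0$ with probability at least $\frac12$. These events are independent. Hence $\sum_ic_i\xi_i\ge7.5\eps M$ with probability at least
\[
\frac12\Par{\frac3{32}}^{1+0.18\log B}\ge\frac1{22\sqrt B}.
\]
By Lemma~\ref{lem:gadget}, $f_i(H_b)=\frac s8(3+\xi_i)$. So on this event,
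\[
\sum_ic_if_i(H_b)\ge\frac s8(7.5-3)\eps M>\eps\cdot\frac{sM}2\ge\eps F(H_b).\qedhere
\]
\end{proof}

\restatelower*
\begin{proof}
We use the Lov\'asz extensions of the functions in Section~\ref{ssec:instance}, which have the stated structural properties. By \eqref{eq:lovasz}, one query to an extension can be answered with at most $s$ queries to the set function. A sparsifier of the extensions is also a sparsifier of the set functions. It therefore suffices to consider algorithms which make $T:=nPs$ set queries. By fixing its randomness, we may assume that the algorithm is deterministic. We show that it is unlikely to return an $\eps$-sparsifier of size at most
\[
Q:=\frac{B\log B}{4\cdot10^4\,\eps^2}=\Omega\Par{\frac n{\eps^2}\cdot\frac{\log n}{\log P}}.
\]

We first make the oracle more informative. On a query $S$ to a summand of block $b$, it reports whether $S\cap V_b$ hits $H_b$. If so, it also reveals $H_b$ and all types in the block, and we call the block \emph{exposed}. By Lemma~\ref{lem:gadget}, this answer determines the value of the summand.

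Let $q:=\lceil8T/B\rceil\le17s^2P$. At most $B/8$ blocks receive more than $q$ queries. Now fix a block $b$ and the data of all other blocks. Until block $b$ is exposed, the queries it receives follow a fixed sequence which does not depend on $H_b$. By Lemma~\ref{lem:gadget} and \eqref{eq:s}, it is exposed by one of its first $q$ queries with probability at most $2qe^{-s/16}\le\frac1{80}$. By Markov's inequality, with probability at least $\frac9{10}$ this happens to at most $B/8$ blocks. In that case, at most $B/4$ blocks are exposed in total.

Condition on all the sets $H_b$ and on a transcript in which at most $B/4$ blocks are exposed and the output $w$ has at most $Q$ nonzero weights. At most $B/4$ blocks contain more than $4Q/B$ of these weights. So at least $B/2$ blocks are unexposed and satisfy the hypothesis of Lemma~\ref{lem:blind}. The oracle never read the types in these blocks, so they are still independent random signs. By Lemma~\ref{lem:blind}, the conditional probability that $w$ gives an $\eps$-sparsifier is at most
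\[
\Par{1-\frac1{22\sqrt B}}^{B/2}\le e^{-\sqrt B/44}.
\]
The algorithm thus succeeds with probability at most $\frac1{10}+e^{-\sqrt B/44}$, which is less than $\frac12$ for large $n$.
\end{proof}

\end{document}
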